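\documentclass{article}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\qedd}{\begin{flushright}{\bf q.e.d.}\end{flushright}}

\begin{document}

\title{Hadamard Manifolds of Maximal Hyperbolic Rank}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every Gromov hyperbolic Hadamard manifold with curvature bounded
below is bilipschitz diffeomorphic to a manifold of pinched negative curvature.
This removes the negative upper curvature bound from the results of \cite{FS},
and it identifies the cocompact Hadamard manifolds of maximal hyperbolic rank. \\
We also prove that every nonpositively curved metric without flat planes on a
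closed manifold is a $C^\infty$ limit of reversible Finsler metrics with Anosov
geodesic flow.
\end{abstract}

\section{Introduction}

In \cite{BF} Brady and Farb found a quasi-isometrically embedded real hyperbolic
space of codimension $k-1$ in every product of $k$ real hyperbolic spaces.
Leuzinger \cite{Le} obtained a corresponding result for symmetric spaces, and
Foertsch and Schroeder \cite{FS} obtained one for products of Hadamard manifolds
of pinched negative curvature. In both papers the subspace is a manifold that has
pinched negative curvature after a bilipschitz change of its metric.

The criterion by which \cite{FS} produces this change is infinitesimal. It asks
for uniformly convex level sets and negative radial curvature. The obvious
necessary condition is Gromov hyperbolicity, which says nothing about small
scales. A Gromov hyperbolic Hadamard manifold may contain flat open sets and
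infinite flat strips, and along such a strip the criterion fails at all times.
We show that the necessary condition is nevertheless sufficient. All manifolds
are smooth, connected and of dimension at least two.

\begin{theorem}\label{pinched}
Let $(X,g)$ be a Hadamard manifold with sectional curvature $-b^2\le K\le 0$.
Then $X$ carries a Riemannian metric of pinched negative curvature that is
bilipschitz equivalent to $g$ if and only if $(X,g)$ is Gromov hyperbolic.
\end{theorem}

The lower curvature bound cannot be omitted, since without it the volume of
balls may grow faster than exponentially. The closest general result known to us
is the theorem of Bonk and Schramm \cite{BoS}, by which $X$ is quasi-isometric to
a convex subset of a real hyperbolic space of large dimension. It does not give a
complete manifold quasi-isometric to $X$.

Suppose now that $X$ covers a closed manifold $M$. Then $X$ is Gromov hyperbolic
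exactly when it contains no flat plane, that is, when $M$ is a visibility
manifold (\cite{Eb1}, \cite{EO}, \cite[III.H.1.5]{BH}). The geodesic flow of such
a manifold need not be Anosov: by \cite{Eb2} one perpendicular parallel Jacobi
field prevents this. All of these fields can be removed by a small perturbation
of the metric of $M$, provided that Finsler metrics are admitted.

\begin{theorem}\label{anosov}
Let $(M,g)$ be a closed Riemannian manifold of nonpositive curvature whose
universal cover contains no flat plane. Then there is a smooth family
$F_\epsilon$, $0\le\epsilon<\epsilon_0$, of reversible Finsler metrics on $M$
such that $F_0$ is the norm of $g$ and the geodesic flow of $F_\epsilon$ is
Anosov for every $\epsilon>0$. In particular, the standard contact structure of
the unit tangent bundle of $M$ has an Anosov Reeb flow.
\end{theorem}

For surfaces this is known, even with Riemannian metrics, by a conformal change
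(compare \cite{JR}). It is a classical question whether a closed visibility
manifold carries a Riemannian metric of negative curvature. Theorems
\ref{pinched} and \ref{anosov} answer its bilipschitz version and its Finsler
Anosov version in all dimensions. They do not answer the question itself. The
metric of Theorem \ref{pinched} is in general not invariant under deck
transformations, and we make no claim about the flag curvature of $F_\epsilon$.

The hyperbolic rank $\rank_h X$ of a metric space $X$ (\cite{Gr}, \cite{BuS}) is
the supremum of the topological dimensions of the boundaries $\partial_\infty Y$,
where $Y$ runs through the proper $CAT(-1)$ spaces that embed
quasi-isometrically in $X$. For a Hadamard manifold of dimension $n$ it is at
most $n-1$ by \cite{BuS}. Theorem \ref{pinched} leads to a description of the
case of equality.

\begin{theorem}\label{maxrank}
Let $X$ be the universal cover of a closed $n$-manifold of nonpositive curvature.
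The following are equivalent:
\begin{description}
\item[i)] $\rank_h X=n-1$,
\item[ii)] $X$ contains no flat plane,
\item[iii)] $X$ is bilipschitz diffeomorphic to a Hadamard manifold of pinched
negative curvature.
\end{description}
\end{theorem}

Finally, applying Theorem \ref{pinched} to each factor and then Theorems 1 and 2
of \cite{FS}, we get the

\begin{corollary}
Let $X_1,\dots,X_k$ be Gromov hyperbolic Hadamard manifolds of dimensions
$m_1,\dots,m_k$ with curvature bounded below. Then a Hadamard manifold of pinched
negative curvature and dimension $m_1+\dots+m_k-k+1$ has a bilipschitz embedding
in $X_1\times\dots\times X_k$. Its boundary realizes the hyperbolic rank of the
product.
\end{corollary}

\section{Proof of Theorem \ref{pinched}}

Gromov hyperbolicity is a bilipschitz invariant of geodesic spaces, so only one
implication needs a proof. We fix $\delta\ge1$ such that any four points of $X$
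satisfy
\begin{equation}\label{four}
d(x,y)+d(z,w)\;\le\;\max\{d(x,z)+d(y,w),\;d(x,w)+d(y,z)\}+2\delta .
\end{equation}
The last step of the construction will be the following result.

\begin{lemma}[{\cite[Lemma 1]{FS}}]\label{stretch}
Let $dt^2+h_t$ be a complete metric of bounded sectional curvature on
$\mathbb R\times N$. Assume that the principal curvatures of the levels of $t$
lie between two positive constants, and that the planes containing $\partial_t$
have curvature less than a negative constant. Then $\lambda^{-2}dt^2+h_t$ has
pinched negative curvature for large $\lambda$.
\end{lemma}

We first show that the hypothesis on the planes containing $\partial_t$ can be
obtained from the other ones by averaging. It is convenient to make the following

\begin{definition}
An expanding flow on a complete Riemannian manifold consists of a smooth function
$r$ and a smooth vector field $W$ such that
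\begin{description}
\item[1)] $dr$, $W$ and the curvature tensor are bounded, and so is each of their
covariant derivatives,
\item[2)] $dr(W)\equiv1$,
\item[3)] there is $c>0$ with $\langle\nabla_eW,e\rangle\ge c|e|^2$ for all
$e\in\ker dr$.
\end{description}
\end{definition}

\begin{lemma}\label{average}
If $(X,g)$ admits an expanding flow, then $g$ is bilipschitz equivalent to a
metric of pinched negative curvature.
\end{lemma}

{\bf Proof of Lemma \ref{average}:}\\
The flow $\psi_t$ of $W$ identifies $X$ with $\mathbb R\times N$, where
$N=r^{-1}(0)$, so that $r=t$ and $W=\partial_t$. Let $g_t$ be the metric that $g$
induces on $\{t\}\times N$. By 1) and 2), $dt^2+g_t$ is bilipschitz equivalent to
$g$. By 1) and 3) there is $c'$ with
\begin{equation}\label{growth}
2c\,g_t\;\le\;\partial_tg_t\;\le\;2c'\,g_t ,
\end{equation}
and hence $e^{-2c's}g_t\le g_{t-s}\le e^{-2cs}g_t$ for $s\ge0$.

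Fix a smooth function $\chi:\mathbb R\to[0,1]$ that equals $1$ on $(-\infty,1]$
and $0$ on $[2,\infty)$. For $S\ge1$ put $\kappa(s)=s^2\chi(s-S)$ and
\[
h_t\;=\;\int_0^\infty\kappa(s)^2\,g_{t-s}\;ds .
\]
The function $\kappa\kappa''$ equals $2s^2$ on $[0,S+1]$, is $O(S^4)$ on
$[S+1,S+2]$ and vanishes afterwards. Therefore
\[
\int_0^\infty\kappa\kappa''\,g_{t-s}\;ds\;\ge\;
\Big(\int_0^12s^2e^{-2c's}ds-O(S^4e^{-2cS})\Big)\,g_t .
\]
We fix $S$ so large that the bracket is a positive number $c_1$.

The metric $h=dt^2+h_t$ is bilipschitz equivalent to $g$. As a tensor on $X$ it
is $dr^2+\int\kappa(s)^2\psi_{-s}^*\gamma\,ds$, where
$\gamma=g(P\cdot,P\cdot)$ and $P=\mathrm{id}-dr\otimes W$. The integral extends
over a compact interval, so 1) shows that each covariant derivative of $h$ with
respect to $g$ is bounded. Thus $h$ has bounded curvature. The inequalities
(\ref{growth}) pass from $g_t$ to $h_t$, so the principal curvatures of the
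levels lie in $[c,c']$.

It remains to estimate the planes containing $\partial_t$. Let $A$ be the shape
operator of the levels for $h$, and let $Y,Z$ be tangent vectors of $N$ at one
point. Integration by parts gives
\begin{align*}
h_t(AY,Z)\;=\;\tfrac12\,\partial_th_t(Y,Z)&=\int_0^\infty\kappa\kappa'\,g_{t-s}(Y,Z)\;ds,\\
\tfrac12\,\partial_t^2h_t(Y,Y)&=\int_0^\infty(\kappa'^2+\kappa\kappa'')\,g_{t-s}(Y,Y)\;ds .
\end{align*}
The Cauchy--Schwarz inequality, applied to the first line with $Z=AY$, yields
\[
h_t(AY,AY)\;\le\;\int_0^\infty\kappa'^2\,g_{t-s}(Y,Y)\;ds .
\]
By the Riccati equation we conclude that
\begin{align*}
h\big(R(Y,\partial_t)\partial_t,Y\big)&=-\tfrac12\,\partial_t^2h_t(Y,Y)+h_t(AY,AY)\\
&\le-\int_0^\infty\kappa\kappa''\,g_{t-s}(Y,Y)\;ds\;\le\;-c_1\,g_t(Y,Y).
\end{align*}
Since $h_t$ and $g_t$ are uniformly comparable, Lemma \ref{stretch} applies to $h$.
\qedd

The gradient of a Busemann function satisfies 3) only with $c=0$. The gradient of
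the distance from a point at distance $T$ satisfies it with $c$ of order $1/T$.
We shall interpolate between many fields of the second kind. Hyperbolicity makes
them differ by $O(1/T)$, with a constant that does not depend on the size of the
region where they are used. The error of a slow interpolation is then smaller
than the gain.

\begin{proposition}\label{flow}
Let $(X,g)$ be a Gromov hyperbolic Hadamard manifold with $-b^2\le K\le0$. Then
some metric bilipschitz equivalent to $g$ admits an expanding flow.
\end{proposition}

{\bf Proof of Proposition \ref{flow}:}\\
Fix $\xi\in\partial_\infty X$ and a Busemann function $r$ that decreases along
the rays to $\xi$. Put $\nu=\nabla r$. By \cite{HI}, $r$ is of class $C^2$, and
$|\nu|=1$, $0\le\Hess r\le b\,g$ and $\Hess r(\cdot,\nu)=0$.

\medskip
{\bf a) A partition of unity.}
A Gromov hyperbolic geodesic space of bounded growth has finite asymptotic
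dimension (\cite{BoS}, \cite{Ro}). This applies to $X$ by volume comparison.
Thus there is $m$ such that for every $L$ there is an open cover $\{U_i\}$ of $X$
by uniformly bounded sets, of multiplicity at most $m$, with each $L$-ball
contained in a member. We may take the cover locally finite. The functions
\[
\varphi_i(x)\;=\;\frac{d(x,X\setminus U_i)}{\sum_jd(x,X\setminus U_j)}
\]
form a Lipschitz partition of unity with $\sum_i|d\varphi_i|\le2m/L$ almost
everywhere. We fix $L$ so that
\begin{equation}\label{slow}
\sum_i|d\varphi_i|\;\le\;\frac1{200\,\delta},
\end{equation}
and then choose $\Lambda$ and points $y_i$ with $U_i\subset B(y_i,\Lambda)$.

\medskip
{\bf b) The vector field.}
Let $T\ge2\Lambda$ be large. In the rest of the proof $C$ denotes constants that
depend only on $b$ and $\delta$. Let $p_i$ be the point at distance $T$ from
$y_i$ on the ray from $y_i$ to $\xi$. Put $\rho_i=d(\cdot,p_i)$ and
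$\nu_i=\nabla\rho_i$. On $U_i$ we have $T/2\le\rho_i\le2T$.

Suppose that $p$ lies on the ray from $y$ to $\xi$. Applying (\ref{four}) to
$x,p,y$ and a point tending to $\xi$ on this ray, we find for all $x\in X$
\begin{equation}\label{ray}
d(x,p)\;\le\;\max\{d(x,y)-d(y,p),\;r(x)-r(p)\}+2\delta .
\end{equation}
For $x\in U_i$ this gives $d(x,p_i)\le r(x)-r(p_i)+2\delta$. Let $x'$ be the
point on the ray from $x$ to $\xi$ with $r(x')=r(p_i)$. A second application of
(\ref{ray}), with $(p_i,x',x)$ in place of $(x,p,y)$, gives
$d(p_i,x')\le4\delta$. The vectors $-\nu_i$ and $-\nu$ at $x$ point to $p_i$ and
$x'$. Comparison of angles therefore shows, for large $T$, that
\begin{equation}\label{angle}
|\nu_i-\nu|\;\le\;16\,\delta/T\qquad\mbox{on }U_i .
\end{equation}
Define $V=\sum_i\varphi_i\nu_i$. This is a Lipschitz vector field, and
\begin{equation}\label{V1}
|V-\nabla r|\;\le\;C/T .
\end{equation}
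Since $\sum_id\varphi_i=0$, we have almost everywhere
\begin{equation}\label{DV}
\nabla_eV\;=\;\sum_i\varphi_i\,\nabla_e\nu_i\;+\;\sum_id\varphi_i(e)\,(\nu_i-\nu).
\end{equation}
By (\ref{slow}) and (\ref{angle}) the second sum has norm at most $|e|/(10T)$.
By Hessian comparison and (\ref{angle}),
\[
\Hess\rho_i(e,e)\;\ge\;\frac{|e|^2-d\rho_i(e)^2}{2T}\;\ge\;
\frac1T\Big(\frac25|e|^2-dr(e)^2\Big)
\]
on $U_i$, if $T$ is large. Consequently
\begin{equation}\label{V2}
\langle\nabla_eV,e\rangle\;\ge\;\frac1T\Big(\frac3{10}|e|^2-dr(e)^2\Big).
\end{equation}
Moreover $\Hess\rho_i(e,\nu)=\Hess\rho_i(e,\nu-\nu_i)$ and
$\Hess r(e,V)=\Hess r(e,V-\nu)$. These Hessians have norm at most $b+1$. With
(\ref{angle}) and (\ref{DV}) it follows that
\begin{equation}\label{V3}
\big|\langle\nabla_eV,\nabla r\rangle+\Hess r(e,V)\big|\;\le\;C|e|/T .
\end{equation}

\medskip
{\bf c) Smoothing.}
By the smoothing theorem of Bemelmans, Min-Oo, Ruh and Abresch (see
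\cite[Theorem 1.12]{CFG}), there are metrics whose curvature tensor and each of
its covariant derivatives are bounded, and which, together with their Levi-Civita
connections, are as close to $g$ and $\nabla$ as we wish, uniformly on $X$. The
volumes of their unit balls are bounded below, so their injectivity radii are
positive \cite{CGT}. Replace $g$ by such a metric.

Now mollify $r$ and $V$ at a small scale in a uniform atlas of normal charts, and
patch the results with a uniform partition of unity. Each covariant derivative of
the new $dr$ and $V$ is bounded. The old $dr$ and $V$ are uniformly Lipschitz.
Hence they change by a uniformly small amount, and, up to a uniformly small
error, $\Hess r$ and $\nabla V$ are replaced by averages of their values at
nearby points.

Conditions (\ref{V2}) and (\ref{V3}) are systems of linear inequalities in
$\Hess r$ and $\nabla V$ with uniformly continuous coefficients. So if the
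smoothing is fine enough, depending on $T$, then (\ref{V1}), (\ref{V2}) and
(\ref{V3}) remain true with $C$ doubled and with $3/10$ replaced by $1/4$. Also
$|\nabla r|$ remains close to $1$. We keep the old notation for the new objects.

\medskip
{\bf d) Normalization.}
For large $T$ the function $a=dr(V)$ takes values in $[1/2,2]$. Inequality
(\ref{V3}) says that $|da|\le C/T$. Put $W=V/a$. Then 1) and 2) hold. For a unit
vector $e\in\ker dr$ we have $|\langle V,e\rangle|\le C/T$ by (\ref{V1}). Hence
\[
\langle\nabla_eW,e\rangle\;=\;\frac{\langle\nabla_eV,e\rangle}{a}
-\frac{da(e)\,\langle V,e\rangle}{a^2}\;\ge\;\frac1{8T}-\frac{4C^2}{T^2}.
\]
As $C$ does not depend on $T$, the right hand side is positive for large $T$.
This is 3).
\qedd

Theorem \ref{pinched} follows from Proposition \ref{flow} and Lemma \ref{average}.
\qedd

\section{Proof of Theorem \ref{anosov}}

Let $X$ be the universal cover of $M$. By the flat plane theorem it satisfies
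(\ref{four}) for some $\delta$. We write $SM$ and $SX$ for the unit tangent
bundles, and $\gamma_v$ for the geodesic with initial vector $v$. The Jacobi
operators $R(\cdot,w)w$ are nonpositive. Therefore, if $v$ and $J$ span a plane
of curvature zero, then
\begin{equation}\label{null}
R(J,v)v\;=\;0\qquad\mbox{and}\qquad R(v,J)J\;=\;0 .
\end{equation}

\begin{definition}
An orthonormal pair $(v,J)$ is called neutral if its parallel translates along
the whole geodesic $\gamma_v$ span planes of curvature zero.
\end{definition}

Given any orthonormal pair $(v,J)$, let $v(s)$ be the parallel translate of $v$
along the geodesic $\gamma_J$. For a smooth function $u$ on the unit tangent
bundle we put
\[
D_Ju(v)=\frac{d}{ds}\Big|_{s=0}u(v(s)),\qquad
D_J^2u(v)=\frac{d^2}{ds^2}\Big|_{s=0}u(v(s)).
\]
A neutral pair need not be tangent to a flat strip. The next lemma shows that, to
second order, it behaves as if it were.

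\begin{lemma}\label{jet}
Let $(v,J)$ be neutral and $t\in\mathbb R$. At $s=0$, the curve
$s\mapsto\gamma_{v(s)}(t)$ has as its velocity the parallel translate $J(t)$ of
$J$ along $\gamma_v$, and its acceleration is zero.
\end{lemma}

{\bf Proof of Lemma \ref{jet}:}\\
By (\ref{null}) the parallel field $J(t)$ is a Jacobi field. It has the initial
data of the variation field, which proves the first assertion.

Write $v$ and $J$ also for the $t$- and $s$-derivatives of $\gamma_{v(s)}(t)$,
and put $A=\nabla_sJ$. Along $s=0$ we have $\nabla_sv=\nabla_tJ=0$. Together with
(\ref{null}) this gives, along $s=0$,
\[
\nabla_tA\;=\;\nabla_s\nabla_tJ\;=\;\nabla_s\nabla_sv
\]
and
\[
\nabla_t^2A\;=\;\nabla_s\nabla_t^2J\;=\;-\nabla_s\big(R(J,v)v\big)
\;=\;-R(A,v)v-(\nabla_JR)(J,v)v .
\]
In particular $A(0)=0$ and $\nabla_tA(0)=0$. For any vector $w$ the second
Bianchi identity reads
\[
(\nabla_JR)(J,v,v,w)+(\nabla_vR)(J,v,w,J)+(\nabla_wR)(J,v,J,v)\;=\;0 .
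\]
The second term vanishes because $R(v,J)J=0$ along all of $\gamma_v$. The third
term vanishes because the sectional curvature attains its maximum at the plane
spanned by $v$ and $J$. Hence $(\nabla_JR)(J,v)v=0$. So $A$ is a Jacobi field
with zero initial data.
\qedd

\begin{proposition}\label{convex}
There is a smooth function $u$ on $SM$ with $u(-v)=u(v)$ and $D_J^2u(v)\ge1$ for
all neutral pairs $(v,J)$.
\end{proposition}

{\bf Proof of Proposition \ref{convex}:}\\
Let $T$ be large and let $\chi$ be the cutoff function from the proof of Lemma
\ref{average}. For $v\in SX$ put $x=\gamma_v(0)$ and $x^\pm=\gamma_v(\pm T)$, and
for $y\in X$ put
\[
w(v,y)\;=\;\chi\big(d(x^+,y)-T\big)\;\chi\big(d(x^-,y)-T\big).
\]
This function is smooth, and it equals $1$ if $d(x,y)\le1$. If $w(v,y)\ne0$, then
$d(x^\pm,y)<T+2$, and (\ref{four}) applied to $x,y,x^+,x^-$ gives
\[
d(x,y)\;<\;2+2\delta .
\]
This bound, which is independent of $T$, is our only use of hyperbolicity. Define
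\[
\bar w(v,y)=\frac{w(v,y)}{\int_Xw(v,z)\,dz},\qquad
u(v)=\int_X\bar w(v,y)\;d(x,y)^2\,dy .
\]
Then $u$ is smooth, even and invariant under deck transformations.

We claim that $D_Jd(x^\pm,y)$ and $D_J^2d(x^\pm,y)$ tend to zero as
$T\to\infty$, uniformly over all neutral pairs $(v,J)$ and all $y$ with
$d(x,y)\le3+2\delta$. By symmetry it suffices to consider $x^+$. Let
$\rho=d(\cdot,y)$. By Lemma \ref{jet},
\[
D_Jd(x^+,y)=d\rho(J(T)),\qquad D_J^2d(x^+,y)=\Hess\rho\,(J(T),J(T)).
\]
Let $\sigma$ be the unit speed geodesic from $x^+$ to $y$. By comparison, the
angle between $\dot\sigma(0)$ and $-\dot\gamma_v(T)$ is $O(1/T)$. Thus
$d\rho(J(T))=O(1/T)$.

Let $E$ be the parallel field along $\sigma$ with $E(0)=J(T)$, and fix $L>0$. For
large $T$ we apply the index lemma to the field $(1-\tau/L)E(\tau)$ on $[0,L]$,
extended by zero. It gives
\[
0\;\le\;\Hess\rho\,(J(T),J(T))\;\le\;\frac1L+
\int_0^L\big|\langle R(E,\dot\sigma)\dot\sigma,E\rangle\big|\,d\tau .
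\]
The integral is a continuous function of $(\dot\sigma(0),E(0))$, and it is
uniformly continuous because $M$ is compact. It vanishes at
$(-\dot\gamma_v(T),J(T))$, since $(v,J)$ is neutral. Hence it tends to zero
uniformly as $T\to\infty$. As $L$ was arbitrary, the claim follows.

The denominator of $\bar w$ is at least the volume of a unit ball, and the
supports have bounded volume. So the claim shows that $D_J\bar w$ and
$D_J^2\bar w$ tend to zero uniformly at neutral pairs. Since $x$ moves along the
geodesic $\gamma_J$, we have $D_J^2\,d(x,y)^2\ge2$. By the product rule,
$D_J^2u\ge2-o(1)$ at neutral pairs, and any large $T$ will do.
\qedd

We now define the metrics. Identify $T^*M$ with $TM$ by means of $g$, and put
\[
H_\epsilon(p)\;=\;|p|\,\big(1-\epsilon\,u(p/|p|)\big).
\]
For small $\epsilon$ this is a reversible Finsler norm on $T^*M$. Let
$F_\epsilon$ be the dual norm. The Hamiltonian flow of $H_\epsilon$ commutes with
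the dilations of the fibres and preserves the Liouville form. It therefore
projects to a flow on $SM$ that preserves the contact distribution $\mathcal E$
and is transverse to it. This flow is smoothly conjugate to the geodesic flow of
$F_\epsilon$.

By Hamilton's equations its generator is $G+\epsilon Y$, where $G$ generates the
geodesic flow $\phi_t$ of $g$ and the integral curves $(x(t),v(t))$ of $Y$ satisfy
\begin{equation}\label{Y}
\dot x=-u\,v-\nabla^{\rm ver}u,\qquad
\nabla_tv=\nabla^{\rm hor}u-\langle\nabla^{\rm hor}u,v\rangle\,v .
\end{equation}
Here $\nabla^{\rm hor}u$ and $\nabla^{\rm ver}u$ are the horizontal and vertical
gradients.

We use the criterion of Lewowicz and Wojtkowski (\cite{Lew}, \cite{Wo}): {\it a
nonsingular flow on a closed manifold, with an invariant hyperplane field
$\mathcal E$ transverse to it, is Anosov if $\mathcal E$ carries a smooth
nondegenerate quadratic form whose Lie derivative along the flow is positive
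definite.}

As usual, write the vectors of $\mathcal E_v$ as pairs $(J,J')$ of vectors
perpendicular to $v$, namely their horizontal and vertical parts. Put
$Q(J,J')=\langle J,J'\rangle$. This form is nondegenerate, and the Jacobi
equation gives
\begin{equation}\label{LG}
(\mathcal L_GQ)(J,J')\;=\;|J'|^2-\langle R(J,v)v,J\rangle\;\ge\;0 .
\end{equation}

\begin{lemma}\label{variation}
If the orthonormal pair $(v,J)$ spans a plane of curvature zero, then
$(\mathcal L_YQ)(J,0)=D_J^2u(v)$.
\end{lemma}

{\bf Proof of Lemma \ref{variation}:}\\
The curve $v(s)$ has initial velocity $(J,0)$. Let $(x(s,t),v(s,t))$ be its image
under the flow of $Y$ at time $t$. Since $\nabla_sv=0$ for $t=0$, we find at
$s=t=0$
\[
(\mathcal L_YQ)(J,0)\;=\;\partial_t\langle\partial_sx,\nabla_sv\rangle
\;=\;\langle J,\nabla_s\nabla_tv\rangle+\langle J,R(\partial_tx,J)v\rangle .
\]
The last term vanishes by (\ref{null}) and the symmetries of $R$. For $t=0$ the
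field $\partial_sx$ is parallel and perpendicular to $v(s)$. So (\ref{Y}) gives
\[
\langle J,\nabla_s\nabla_tv\rangle
\;=\;\partial_s\langle\partial_sx,\nabla^{\rm hor}u\rangle
\;=\;\partial_s^2\,u(v(s)).
\]
\qedd

For $S>0$ let $\mathcal N_S$ be the set of unit vectors $(J,0)\in\mathcal E$ such
that the parallel translates of $(v,J)$ along $\gamma_v|_{[-S,S]}$ span planes of
curvature zero. These sets are compact, and as $S\to\infty$ they decrease to the
set of neutral pairs. By Proposition \ref{convex} and Lemma \ref{variation} we
can fix $S$ so that $\mathcal L_YQ>0$ on $\mathcal N_S$. Consider
\[
P\;=\;\int_{-S}^S\phi_t^*Q\;dt,\qquad\mbox{so that}\qquad
\mathcal L_GP\;=\;\int_{-S}^S\phi_t^*(\mathcal L_GQ)\;dt .
\]
By (\ref{LG}) the form $\mathcal L_GP$ is nonnegative, and its null vectors of
unit length lie in $\mathcal N_S$. The unit sphere bundle of $\mathcal E$ is
compact. Hence there is $\mu>0$ such that $\mathcal L_YQ+\mu\,\mathcal L_GP$ is
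positive definite.

The form $Q_\epsilon=Q+\epsilon\mu P$ is nondegenerate for small $\epsilon$, and
\[
\mathcal L_{G+\epsilon Y}\,Q_\epsilon\;=\;\mathcal L_GQ
\;+\;\epsilon\,\big(\mathcal L_YQ+\mu\,\mathcal L_GP\big)
\;+\;\epsilon^2\mu\,\mathcal L_YP .
\]
The first term is nonnegative, and for small $\epsilon>0$ the second one
dominates the third. So the sum is positive definite, and the flow of
$G+\epsilon Y$ is Anosov.
\qedd

\section{Proof of Theorem \ref{maxrank}}

Condition ii) implies iii) by the flat plane theorem and Theorem \ref{pinched}.
Condition iii) implies i), because the hyperbolic rank is a quasi-isometry
invariant and equals $n-1$ for a Hadamard $n$-manifold of pinched negative
curvature (\cite{BuS}, \cite{FS}). The remaining implication is the following

\begin{lemma}\label{flat}
Let $X$ be the universal cover of a closed $n$-manifold of nonpositive curvature.
If $X$ contains a flat plane, then $\rank_hX\le n-2$.
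\end{lemma}

{\bf Proof of Lemma \ref{flat}:}\\
Let $f:Y\to X$ be a quasi-isometric embedding of a proper $CAT(-1)$ space. Using
a partition of unity on $Y$ and centres of mass in $X$, we may assume that $f$ is
continuous.

A geodesic triangle contained in $f(Y)$ lifts to a triangle of uniform
quasi-geodesics in $Y$. By the Morse lemma it is uniformly thin. On the other
hand, by cocompactness there is a flat plane within bounded distance of every
point of $X$. Hence there is $R$ such that $f(Y)$ contains no ball of radius $R$.
Let $\mathcal P$ be a maximal $1$-separated subset of $X\setminus f(Y)$. Every
point of $X$ is within distance $R+1$ of $\mathcal P$.

Let $B$ be the set of points having at least two nearest points in $\mathcal P$.
For $p\ne q$ the gradients of $d(\cdot,p)$ and $d(\cdot,q)$ are distinct wherever
these two functions agree. So the bisector of $p$ and $q$ is a smooth
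hypersurface, and the rays from $p$ cross it transversally. The set $B$ is closed
and lies in countably many bisectors, whence $\dim B\le n-1$. Move each point of
$X\setminus\mathcal P$ radially away from its nearest point of $\mathcal P$ until
it reaches $B$. By transversality this defines a continuous retraction
$\pi:X\setminus\mathcal P\to B$, and it moves points by at most $R+1$.

For $\eta\in\partial_\infty Y$ let $c_\eta$ be the ray to $\eta$ from a fixed
base point. Consider the continuous maps
\[
\partial_\infty Y\times[1,2]\longrightarrow B,\qquad
(\eta,s)\longmapsto\pi\big(f(c_\eta(st))\big).
\]
The fibres of $\pi\circ f$ are uniformly bounded in $Y$. Therefore the diameters
of the fibres of these maps, measured with a visual metric on
$\partial_\infty Y$, tend to zero uniformly as $t\to\infty$. A compact metric
space that maps with arbitrarily small fibres to a space of dimension at most
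$n-1$ has itself dimension at most $n-1$. Taking the product with an interval
raises the dimension of a nonempty compact metric space by one (see \cite{HW} for
both facts). Thus $\dim\partial_\infty Y\le n-2$.
\qedd

\begin{thebibliography}{CFG}

\bibitem[BoS]{BoS} M. Bonk and O. Schramm, {\it Embeddings of Gromov hyperbolic
spaces}, Geom. Funct. Anal. 10 (2000), 266--306.

\bibitem[BF]{BF} N. Brady and B. Farb, {\it Filling-invariants at infinity for
manifolds of nonpositive curvature}, Trans. Amer. Math. Soc. 350 (1998),
3393--3405.

\bibitem[BH]{BH} M. Bridson and A. Haefliger, {\it Metric Spaces of Non-Positive
Curvature}, Springer, 1999.

\bibitem[BuS]{BuS} S. Buyalo and V. Schroeder, {\it Hyperbolic rank and
subexponential corank of metric spaces}, Geom. Funct. Anal. 12 (2002), 293--306.

\bibitem[CFG]{CFG} J. Cheeger, K. Fukaya and M. Gromov, {\it Nilpotent structures
and invariant metrics on collapsed manifolds}, J. Amer. Math. Soc. 5 (1992),
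327--372.

\bibitem[CGT]{CGT} J. Cheeger, M. Gromov and M. Taylor, {\it Finite propagation
speed, kernel estimates for functions of the Laplace operator, and the geometry
of complete Riemannian manifolds}, J. Differential Geom. 17 (1982), 15--53.

\bibitem[Eb1]{Eb1} P. Eberlein, {\it Geodesic flow in certain manifolds without
conjugate points}, Trans. Amer. Math. Soc. 167 (1972), 151--170.

\bibitem[Eb2]{Eb2} P. Eberlein, {\it When is a geodesic flow of Anosov type? I},
J. Differential Geom. 8 (1973), 437--463.

\bibitem[EO]{EO} P. Eberlein and B. O'Neill, {\it Visibility manifolds}, Pacific
J. Math. 46 (1973), 45--109.

\bibitem[FS]{FS} T. Foertsch and V. Schroeder, {\it Hyperbolic rank of products},
Proc. Amer. Math. Soc. 133 (2005), 557--563; arXiv preprint, 2002.

\bibitem[Gr]{Gr} M. Gromov, {\it Asymptotic invariants of infinite groups},
London Math. Soc. Lecture Note Ser. 182, Cambridge University Press, 1993.

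\bibitem[HI]{HI} E. Heintze and H.-C. Im Hof, {\it Geometry of horospheres},
J. Differential Geom. 12 (1977), 481--491.

\bibitem[HW]{HW} W. Hurewicz and H. Wallman, {\it Dimension Theory}, Princeton
University Press, 1941.

\bibitem[JR]{JR} D. Jane and R. Ruggiero, {\it Boundary of Anosov dynamics and
evolution equations for surfaces}, Math. Nachr. 287 (2014), 2002--2020.

\bibitem[Le]{Le} E. Leuzinger, {\it Corank and asymptotic filling-invariants for
symmetric spaces}, Geom. Funct. Anal. 10 (2000), 863--873.

\bibitem[Lew]{Lew} J. Lewowicz, {\it Lyapunov functions and topological
stability}, J. Differential Equations 38 (1980), 192--209.

\bibitem[Ro]{Ro} J. Roe, {\it Hyperbolic groups have finite asymptotic
dimension}, Proc. Amer. Math. Soc. 133 (2005), 2489--2490.

\bibitem[Wo]{Wo} M. Wojtkowski, {\it Magnetic flows and Gaussian thermostats on
manifolds of negative curvature}, Fund. Math. 163 (2000), 177--191.

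\end{thebibliography}

\end{document}
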